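\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\E{\mathbb E}
\def\P{\mathbb P}
\def\X{\mathcal X}
\def\N{\mathcal N}
\def\L{\mathcal L}
\def\B{\mathcal B}
\def\EE{\mathcal E}
\def\dd{\mathsf d}
\def\tr{\tilde\rho}
\def\tu{\tilde u}
\def\tz{\tilde z}
\def\eps{\varepsilon}

\begin{document}

\title[Polynomial stability of a stochastic viscous gas]{Moment estimates
and polynomial stability for the one-dimensional stochastic compressible
Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Compressible fluids, invariant measures, degenerate dissipation,
polynomial mixing.}

\begin{abstract}
A viscous barotropic gas in an interval, driven by a white-in-time body
force, is shown to have an invariant measure for every adiabatic exponent
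$\gamma\ge1$. Under any such measure the $H^1$-norms of density and velocity
and the supremum of the inverse density have moments of all orders. If
sufficiently many modes are forced, the invariant measure is unique and
attracts every solution faster than any power of time. Neither the data nor
the noise need be small.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

We investigate the ergodic properties of a viscous gas which is confined to
the interval $(0,1)$ and stirred by a random force. Its density $\rho$ and
velocity $u$ satisfy
\begin{equation}\label{ns}
\rho_t+(\rho u)_x=0,\qquad
d(\rho u)+(\rho u^2+p)_x\,dt=u_{xx}\,dt+\rho\,d\eta ,
\end{equation}
with $u(t,0)=u(t,1)=0$ and pressure $p=a\rho^\gamma$, where $a>0$ and
$\gamma\ge1$. Viscosity, total mass and length have been scaled to one. The
noise is $\eta(t,x)=\sum_k\sigma_k(x)\beta_k(t)$, where the $\beta_k$ are
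independent Brownian motions on $(\Omega,\mathcal F,(\mathcal F_t),\P)$ and
\begin{equation}\label{noise}
\sigma_k\in H^3\cap H^1_0,\qquad \sum_k\|\sigma_k\|_{H^3}^2\le Q<\infty .
\end{equation}

The well-posedness theory of such equations goes back to \cite{TF}. In the
isothermal case $\gamma=1$ an invariant measure was constructed by Coti
Zelati, Glatt-Holtz and Trivisa \cite{CGT}. The restriction on $\gamma$ has
a structural reason. The natural dissipation for the density is
$\int\rho^{\gamma-3}\rho_x^2\,dx$, and it keeps $\rho$ away from zero only if
$\gamma=1$. For other exponents, stationary weak solutions of the
three-dimensional system were obtained in \cite{BFHM}, and invariant measures
for a one-dimensional system with capillarity in \cite{DPS}. To our knowledge
two questions about \eqref{ns} have remained open: whether an invariant
measure exists if $\gamma>1$, and whether it is unique for any value of
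$\gamma$, including $\gamma=1$.

We answer the first question for all $\gamma\ge1$ and all noises
\eqref{noise}, with moment estimates of every order (Corollary \ref{exist}).
We answer the second one when the first $N$ sine modes are forced, where $N$
depends only on $a,\gamma,Q$. In that case the law of the solution converges
to the invariant measure at the rate $t^{-q}$ for every $q$ (Theorem
\ref{mix}). We do not know whether the rate is exponential.

The guiding idea is taken from the work of Es-Sarhir, von Renesse and Stannat
\cite{ERS} on the equation $du=(\arctan u_x)_x\,dt+\sigma\,dW$. There two
solutions approach each other at a rate $1/G$ which degenerates when their
$H^1$-norms are large. Jensen's inequality
$\int_0^tG^{-1}\ge t^2/\int_0^tG$ then turns moment estimates into a rate of
convergence. The gas has a similar degeneracy, since its particle positions
solve $X_t=(\log X_y)_y+w$, with $w$ the effective velocity defined in
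\eqref{zw}. However, its flow is not known to be contractive, and moment
estimates are not supplied by the usual entropies. We obtain the moments from
a weighted entropy which remains dissipative near the vacuum (Lemma
\ref{weighted}). We obtain a degenerate contraction, up to a small error, by
a feedback on finitely many modes of the velocity and of the mass
distribution (Theorem \ref{contr}).

Several tools are classical. The effective velocity is due to Kanel'
\cite{Ka}, see also \cite{BD}, and the variable $\zeta$ in \eqref{zw} comes
from Kazhikhov and Shelukhin \cite{KS}. For energies with a cross term see
\cite{SZ}, and for relative entropies see \cite{FJN}. The use of Girsanov's
theorem for a feedback on low modes follows \cite{EMS,Ha,KuS} and, for
polynomial rates, \cite{DO}.

\smallskip
We write $\|\cdot\|$ for the norm of $L^2(dx)$. The phase space is
\[
\X=\Big\{z=(\rho,u)\in H^1\times H^1_0:\ \rho>0,\ \int\rho\,dx=1\Big\}.
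\]
We also use the weaker metric $\dd(z,\tz)=\|\rho-\tr\|+\|u-\tu\|$, which has
the same Borel sets. With $e(v)=a\int_1^v(1-s^{-\gamma})\,ds\ge0$, the energy
and the size of a state are
\begin{align*}
E(z)&=\int\rho\Big(\frac{u^2}2+e(1/\rho)\Big)dx,\\
\N(z)&=\exp\big(E(z)^{3/4}\big)\big(1+\|u_x\|+\|\rho_x\|+\|1/\rho\|_\infty\big).
\end{align*}
Put $S=u_x-p$. A \emph{solution} on $[0,T]$ is a path $z\in C([0,T];\X)$ with
$u\in L^2(0,T;H^2)$ and $u-\eta\in H^1(0,T;L^2)$ such that
\[
\rho_t+(\rho u)_x=0,\qquad (u-\eta)_t+uu_x=S_x/\rho .
\]
This makes sense for each path $\eta\in C([0,T];H^3\cap H^1_0)$ with
$\eta(0)=0$.

Let $X(t,\cdot)$ be the inverse of the mass coordinate
$y=\int_0^x\rho(t,x')\,dx'$. Regard $\rho,u,p,S,\sigma_k$ as functions of $y$
by composing with $X$, and put $v=X_y=1/\rho$ and $\theta=\log v$. Then
$\int v\,dy=1$, and \eqref{ns} is equivalent to
\begin{equation}\label{lag}
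X_t=u,\qquad du=S_y\,dt+\sum_k\sigma_k\,d\beta_k,\qquad
S=\frac{u_y}v-p=\theta_t-p .
\end{equation}

\begin{lemma}\label{local}
For $z\in\X$ and $\eta\in C([0,\infty);H^3\cap H^1_0)$ with $\eta(0)=0$ there
is a unique maximal solution on an interval $[0,T^*)$. If $T^*<\infty$, then
$\N(z_t)\to\infty$ as $t\uparrow T^*$. For each $R$ there is $T>0$ such that,
on the set of data with $\N(z)\le R$ and $\sup_{t\le1}\|\eta\|_{H^3}\le R$,
we have $T^*>T$ and the map
\[
H^2\times H^1\times C([0,1];H^3)\ni(X_0,u_0,\eta)\mapsto
(X,u)\in C([0,T];H^2\times H^1)
\]
is Lipschitz. Existence, uniqueness and the blow-up criterion persist if one
adds to \eqref{lag} a force $\sum_{i\le N}h_i(t,X,u)\sin(\pi iX)$ whose
coefficients are bounded and Lipschitz in $(X,u)\in H^2\times H^1$ on the
sets $\{\N\le R\}$, locally uniformly in $t$.
\end{lemma}

\begin{proof}
In terms of $\bar u=u-\eta(t,X)$ the system reads $X_t=\bar u+\eta(t,X)$ and
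\begin{equation}\label{fix}
\bar u_t-(\rho_0\bar u_y)_y=\big((\rho-\rho_0)\bar u_y\big)_y
+v\,\eta_{xx}(t,X)-p_y-\eta_x(t,X)\,u .
\end{equation}
Let $\bar u$ range over a ball of
$H^1(0,T;L^2)\cap C([0,T];H^1_0)\cap L^2(0,T;H^2)$. As $\eta\in H^3$, the map
$X\mapsto\eta(t,X)$ is Lipschitz in $H^2$ on a neighbourhood of $X_0$ among
the diffeomorphisms of $[0,1]$. For small $T$ the first equation therefore
determines $X$, with $\sup_t\|X-X_0\|_{H^2}\le C\sqrt T$ and with Lipschitz
constant $C\sqrt T$ with respect to $\bar u$. Since $H^1$ is an algebra, the
right side of \eqref{fix} has norm and Lipschitz constant at most $C\sqrt T$
in $L^2(0,T;L^2)$. The same is true of the additional force. The operator
$-\partial_y\rho_0\partial_y$ is positive and self-adjoint with domain
$H^2\cap H^1_0$, so it has maximal $L^2$-regularity. All constants depend only
on the stated bounds, and the contraction principle gives the assertions.
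\end{proof}

The solution is thus a measurable, non-anticipating function of $(z,\eta)$.
We shall see that it is almost surely global. It then defines a Markov
semigroup $P_tf(z)=\E_zf(z_t)$ on $\X$.

\section{Moment estimates}

We control the solution on unit time intervals by
\[
\Xi_t=\sup_{t\le s\le t+1}\N(z_s)+\int_t^{t+1}\|u_{xx}(s)\|^2\,ds .
\]
In this section constants depend only on $a,\gamma,Q$ and on the exponents in
the statements.

\begin{theorem}\label{mom}
Almost surely $T^*=\infty$. For every integer $k\ge1$ there are $c,C,\ell>0$
and a function $W_k$ on $\X$ such that, for all $z\in\X$ and $t\ge0$,
\begin{equation}\label{lyap}
\N^k\le W_k\le C\N^\ell,\qquad P_tW_k\le e^{-ct}W_k+C,
\end{equation}
and
\begin{equation}\label{xi}
\E_z\,\Xi_t^k\le C+Ce^{-ct}\N(z)^\ell .
\end{equation}
\end{theorem}

\begin{proof}
We work in mass coordinates, on $[0,T^*)$. Integrals are with respect to
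$dy$, and $|\cdot|_2$ is the norm of $L^2(dy)$. For a real It\^o process $V$
we denote its drift by $\L V$ and the density of its quadratic variation by
$[V]$. The letter $\Theta$ stands for any quantity bounded by
$Ce^{C\sqrt E}$. Note that $|u|_2^2\le2E$.

Define
\[
Jf(y)=\int_0^1v(y')\int_{y'}^yf(y'')\,dy''\,dy',
\]
so that $|Jf|\le\int|f|$, and put
\begin{equation}\label{zw}
\zeta=\theta-Ju,\qquad w=-\zeta_y=u-\theta_y,\qquad m=|u|_2^2+\int pv .
\end{equation}
Since $\int pv=a+(\gamma-1)\int e(v)$, we have
\begin{equation}\label{mbd}
a+|u|_2^2\le m\le C(1+E).
\end{equation}
From \eqref{lag}, $v_t=u_y$ and $\int vS=-\int pv$ we obtain
$d(Ju)=(S+m)\,dt+\sum_ks_k\,d\beta_k$, where $s_k=J\sigma_k$. Using
$p=ae^{-\gamma\theta}$ it follows that
\begin{equation}\label{dz}
d\zeta=(p-m)\,dt-\sum_ks_k\,d\beta_k,\qquad
dw=\gamma p\,(u-w)\,dt+\sum_k\sigma_k\,d\beta_k ,
\end{equation}
in $H^1$ and in $L^2$, respectively. Both $\sum_k\sigma_k^2$ and
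$\sum_ks_k^2$ are bounded by $Q$.

\smallskip
We begin with the energy $E=\int(u^2/2+e(v))$. Since
$\sup|u|^2\le\int u_y^2/v$,
\[
\L E=-\int\frac{u_y^2}v+\frac12\int\sum_k\sigma_k^2\le-|u|_2^2+\frac Q2 .
\]
Put $\EE=2+E-\frac12\int\zeta$. We have
$0\le-\int\theta=\int(v-1-\log v)\le a^{-1}\int e(v)$, and therefore
$1+E/2\le\EE\le C(1+E)$. By \eqref{dz} and the convexity of $e$,
\[
\L\int\zeta=\int(a-p)(v-1)-|u|_2^2\ge\int e(v)-|u|_2^2 .
\]
Hence
\begin{equation}\label{en}
\L\EE\le-\frac E2+\frac Q2,\qquad [\EE]\le C\EE .
\end{equation}
For $U_n=\exp(n\EE^{3/4})$ this gives
\begin{equation}\label{un}
\L U_n\le U_n\big(-c\,\EE^{3/4}+C\EE^{1/2}\big)\le-U_n+C .
\end{equation}
Observe also that any $\Theta$ satisfies $\Theta\le\frac12U_n+C$.

\smallskip
Large densities are controlled by $V_1=\int e^{-4\gamma\zeta}$. We have
$p\ge ae^{-\gamma|u|_2}e^{-\gamma\zeta}$ and
$\int e^{-5\gamma\zeta}\ge V_1^{5/4}$. Moreover $[V_1]\le CV_1^2$. So
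\eqref{mbd} and \eqref{dz} yield
\begin{equation}\label{v1}
\L V_1^n\le nV_1^n\Big(-4\gamma a\,e^{-\gamma|u|_2}V_1^{1/4}+C(1+E)\Big)
\le-V_1^n+\Theta .
\end{equation}
For the last step, note that either the bracket is at most $-1$ or
$V_1\le\Theta$.

\smallskip
The main difficulty is the vacuum, where the damping rate $\gamma p$ of $w$
vanishes. There, on the other hand, the drift of $\zeta$ is close to $-m$. We
exploit this by a weight which increases with $\zeta$. Let
$\varphi(s)=3+\arctan s+e^s$. One checks directly that
\begin{equation}\label{phi}
\varphi\ge1,\qquad |\varphi''|\le\varphi'\le\varphi,\qquad
\varphi(s)\le6(1+s_-^2)\,\varphi'(s),
\end{equation}
where $s_-=\max(-s,0)$. For $0<\eps\le\frac12$ put
$V_2=\int\varphi(\eps\zeta)\,w^2$. From
$\sup e^{-2\gamma\zeta}\le\int e^{-2\gamma\zeta}(1+2\gamma|w|)$ and
$|w|_2^2\le V_2$ we get
\begin{equation}\label{sup}
\sup e^{-\gamma\zeta}\le CV_1^{1/4}(1+V_2)^{1/4}.
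\end{equation}

\begin{lemma}\label{weighted}
Let $n\ge2$ be an integer and let $4\eps nQ\le a$. Then, with constants
depending also on $\eps$,
\[
\L V_2^n\le-cV_2^n+CV_1^n+\Theta .
\]
\end{lemma}

\begin{proof}
Below $\varphi$ and its derivatives are evaluated at $\eps\zeta$. Put
$Y=\eps m\int\varphi'w^2$ and $Z=\int\varphi pw^2$. The map
$(\zeta,w)\mapsto V_2$ is smooth on $H^1\times L^2$, so by It\^o's formula
\begin{align*}
\L V_2=\int\Big(&\eps\varphi'(p-m)w^2+\frac{\eps^2}2\varphi''w^2\sum_ks_k^2
+2\gamma\varphi p\,(uw-w^2)\\
&+\varphi\sum_k\sigma_k^2-2\eps\varphi'w\sum_ks_k\sigma_k\Big).
\end{align*}
The terms containing $p$ are bounded by
$\gamma\varphi pu^2-\frac12\varphi pw^2$. Since $m\ge a$, the term with
$\varphi''$ is at most $\frac14\eps m\varphi'w^2$, and the last term is at
most $\frac14\eps m\varphi'w^2+C\varphi$. Thus
\[
\L V_2\le-\frac12(Y+Z)+C\int\varphi+\gamma|u|_2^2\sup(\varphi p).
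\]
The coefficient of $d\beta_k$ is
$-\eps\int\varphi'w^2s_k+2\int\varphi w\sigma_k$. Since
$\eps\int\varphi'w^2$ is bounded both by $\eps V_2$ and by $Y/a$,
\[
[V_2]\le\frac{2\eps Q}a\,V_2Y+8QV_2\int\varphi .
\]
By the choice of $\eps$ it follows that
\begin{equation}\label{v2n}
\L V_2^n\le nV_2^{n-1}\Big(-\frac14(Y+Z)+C\int\varphi
+\gamma|u|_2^2\sup(\varphi p)\Big).
\end{equation}

At a point where $\theta\le0$ we have $p\ge a$. At a point where $\theta>0$
we have $\zeta\ge-|u|_2$, so that
$\varphi\le6(1+|u|_2^2)\varphi'\le Cm\varphi'$ by \eqref{phi} and
\eqref{mbd}. Therefore
\[
V_2\le C(Y+Z).
\]
Next, $\int\varphi\le5+e^{|u|_2}\int v^\eps\le\Theta$. Furthermore
$\varphi p\le\Theta(1+e^{-\gamma\zeta})$, because $\eps\le\gamma$. By
\eqref{sup} and Young's inequality the bracket in \eqref{v2n} is at most
\[
-cV_2+\Theta(1+V_1)^{1/4}(1+V_2)^{1/4}
\le-\frac c2V_2+\Theta(1+V_1)^{1/3}.
\]
One more application of Young's inequality proves the lemma.
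\end{proof}

Let $R=1+|u|_2+|\theta_y|_2+\sup v+\sup\rho$. As $v$ takes the value $1$
somewhere, $\sup\sqrt v\le1+\frac12|\theta_y|_2$. Together with \eqref{sup}
this shows, uniformly in $\eps$,
\begin{equation}\label{rbd}
R\le(1+V_1+V_2)\,\Theta .
\end{equation}

It remains to estimate $V_3=|u_y|_2^2$. It\^o's formula in the triple
$H^2\cap H^1_0\subset H^1_0\subset L^2$ gives
\[
\L V_3=-2\int u_{yy}\big(\rho u_{yy}-\rho\theta_yu_y+\gamma p\theta_y\big)
+\sum_k|(\sigma_k)_y|_2^2 ,
\]
and the last sum is at most $QR$. We have $V_3\le|u|_2|u_{yy}|_2$, and hence
$\sup|u_y|\le C|u|_2^{1/4}|u_{yy}|_2^{3/4}$. Young's inequality then yields
\begin{equation}\label{v3}
\L V_3\le-\frac{|u_{yy}|_2^2}R+CR^C,\qquad [V_3]\le CRV_3 .
\end{equation}
Since $|u_{yy}|_2^2\ge V_3^2/R^2$, for $n\ge2$ there is an exponent $j_n$
with
\begin{equation}\label{v3n}
\L V_3^n\le-V_3^n+CR^{j_n}.
\end{equation}

Now let $n=6k$, choose an integer $n'\ge\max(2j_n,18k)$, and choose $\eps$
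according to Lemma \ref{weighted} for the exponent $n'$. By \eqref{rbd},
$R^{n'/2}\le C(V_1^{n'}+V_2^{n'})+\Theta$. Put
\[
W=V_3^n+A_2V_2^{n'}+A_1V_1^{n'}+U_n .
\]
Taking first $A_2$ and then $A_1$ large, we deduce from \eqref{un},
\eqref{v1}, Lemma \ref{weighted} and \eqref{v3n} that
\begin{equation}\label{lw}
\L W\le-cW+C .
\end{equation}
Changing variables, $\|u_x\|^2\le RV_3$ and $\|\rho_x\|^2\le R^5$. Thus
$\N\le CR^3(1+V_3)\exp(E^{3/4})$, and so $\N^k\le CW$. Conversely, $R$,
$V_3$, $U_1$ and $\sup e^{|\zeta|}$ are bounded by $C\N^C$, and hence so is
$W$. Let $W_k$ be a suitable multiple of $W$. Stopping when $\N$ reaches a
large level, we obtain $T^*=\infty$ from \eqref{lw} and Lemma \ref{local}.
Fatou's lemma then gives \eqref{lyap}.

Finally, $W_{2k}(z_t)+C(1-t)$ is a nonnegative supermartingale on $[0,1]$.
By the maximal inequality, $\sup_{t\le1}\N(z_t)^{2k}$ has a weak first
moment, so that $\E_z\sup_{t\le1}\N(z_t)^k\le C\N(z)^C$ for every $k$.
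Integrating \eqref{v3} and using the Burkholder--Davis--Gundy inequality
gives a bound of the same form for every moment of
$\int_0^1|u_{yy}|_2^2R^{-1}dt$. As
$\|u_{xx}\|^2\le CR^C(1+|u_{yy}|_2^2)$, we conclude that
$\E_z\Xi_0^k\le C\N(z)^C$. The Markov property and \eqref{lyap} now give
\eqref{xi}.
\end{proof}

We shall need the following consequence for time averages. It is important
that the slope $B_j$ does not depend on $q$.

\begin{cor}\label{avg}
For each integer $j\ge1$ there is $B_j\ge1$ with the following property. For
each $q\ge1$ there are $C,\ell$ such that
\[
\P_z\Big(\sum_{i<n}\Xi_i^j\ge B_jn+L\Big)\le C\N(z)^\ell(n+L)^{-q},
\qquad n\ge1,\ L\ge0 .
\]
\end{cor}

\begin{proof}
By Theorem \ref{mom}, $\E_z\Xi_0^j\le CW_k(z)$ for some $k$. By \eqref{lyap}
a large multiple $V$ of $W_k$ satisfies
$\E_z\big(\Xi_0^j+V(z_1)\big)\le V(z)+B_j-1$ for some constant $B_j\ge1$.
Hence
\[
\sum_{i<n}\Xi_i^j\le V(z)+(B_j-1)n+M_n ,
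\]
where $M_n$ is the martingale whose increments are the variables
$\Xi_i^j+V(z_{i+1})$, centred conditionally on $\mathcal F_i$. By \eqref{xi}
and Burkholder's inequality, $\E_z|V(z)+M_n|^{2q}\le C\N(z)^\ell n^q$. The
claim follows from Markov's inequality.
\end{proof}

\section{Degenerate contraction and invariant measures}

We return to the variable $x$ and compare two solutions $z=(\rho,u)$ and
$\tz=(\tr,\tu)$, driven by $\eta$ and by $\eta+\int_0^\cdot h\,ds$,
respectively. Put
\[
r=\rho-\tr,\qquad M(x)=\int_0^xr\,dx',\qquad \omega=u-\tu .
\]
Both $M$ and $\omega$ vanish at $x=0$ and $x=1$. Let $\Pi_N$ be the
orthogonal projection of $L^2$ onto the span of $\sin(\pi ix)$,
$1\le i\le N$. The following estimates hold path by path.

\begin{theorem}\label{contr}
There are $C_0\ge1$ and an integer $j\ge1$, depending only on $a$ and
$\gamma$, such that the following holds with
\[
g(t)=C_0\big(\N(z_t)+\N(\tz_t)\big)^j,\qquad
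G(t)=g(t)^2\big(1+\|u_{xx}(t)\|^2\big).
\]
\begin{itemize}
\item[(i)] If $h=0$, then
$\dd(z_t,\tz_t)^2\le g(t)g(0)\,\dd(z_0,\tz_0)^2\exp\big(\int_0^tG\big)$.
\item[(ii)] Let $\Lambda\ge2$ and $N\ge\Lambda^{13}$. If
\begin{equation}\label{feed}
h=\Pi_N\big(\Lambda^4\omega-\Lambda^{12}\rho M\big)
\end{equation}
on $[0,t]$, then $\|h\|^2\le\Lambda^{24}g\,\dd(z,\tz)^2$ on $[0,t]$, and
\[
\dd(z_t,\tz_t)^2\le\Lambda^{12}g(t)g(0)\,\dd(z_0,\tz_0)^2
\exp\Big(-\frac{t^2}{\int_0^tG}+\frac1\Lambda\int_0^tG\Big).
\]
\end{itemize}
\end{theorem}

\begin{proof}
We write $\Gamma$ for any quantity of the form $C(\N(z_t)+\N(\tz_t))^C$, with
$C$ depending only on $a$ and $\gamma$. Put $b=1+\|u_{xx}\|$. Then
$\rho^{\pm1},\tr^{\pm1},\|\rho_x\|\le\Gamma$, $|p-\tilde p|\le\Gamma|r|$ and
$\|u_x\|_\infty+\|S_x\|\le\Gamma b$. The noise cancels in the equations for
the differences, which read
\begin{align*}
M_t+\tu M_x&=-\rho\omega,\\
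\tr(\omega_t+\tu\omega_x)&=\omega_{xx}-(p-\tilde p)_x-\frac r\rho S_x
-\tr u_x\omega-\tr h .
\end{align*}
Let $H=\int\tr\log(\tr/\rho)$ and $I=\int\tr\omega M$. Both densities have
mass one, so $\Gamma^{-1}\|r\|^2\le H\le\Gamma\|r\|^2$. The two continuity
equations give
\begin{equation}\label{dH}
H'=-\int\rho\omega\Big(\frac{\tr}\rho\Big)_x
=-\int\omega_xr-\int\frac{\rho_x}\rho\,\omega r .
\end{equation}
Using $(\int\tr f)'=\int\tr(f_t+\tu f_x)$ we also find
\begin{align}
\Big(\frac12\int\tr\omega^2\Big)'&=-\|\omega_x\|^2+\int(p-\tilde p)\omega_x
-\int\frac r\rho S_x\omega-\int\tr u_x\omega^2-\int\tr h\omega,\label{dw}\\
\Big(\frac12\int\tr M^2\Big)'&=-\int\rho\tr\,\omega M,\label{dM}\\
I'&=-\int\omega_xr+\int(p-\tilde p)r-\int\frac r\rho S_xM\nonumber\\
&\qquad-\int\tr u_x\omega M-\int\tr hM-\int\rho\tr\,\omega^2.\label{dI}
\end{align}

Let $h=0$ and $F_0=\frac12\int\tr\omega^2+H$. Since
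$\|\omega\|_\infty\le\|\omega_x\|$, \eqref{dH} and \eqref{dw} give
$F_0'\le\Gamma b^2F_0$. As $F_0$ and $\dd(z,\tz)^2$ agree up to a factor
$\Gamma$, this proves (i).

For (ii) put $\lambda=\Lambda^4$, $K=\Lambda^{12}$ and
\[
F=\frac12\int\tr(\omega^2+KM^2)+\Lambda(H-I).
\]
Since $K\ge4\Lambda^2$, we have
$\Lambda|I|\le\frac14\int\tr(\omega^2+KM^2)$. In particular
\begin{equation}\label{equiv}
\Gamma^{-1}\dd(z,\tz)^2\le F\le K\Gamma\,\dd(z,\tz)^2 .
\end{equation}
With $A^2=\int\tr\omega^2$ and $\|M\|_\infty^2\le2\|M\|\|r\|$ we also get
\begin{equation}\label{sizes}
A^2\le4F,\quad \|r\|^2\le\frac{\Gamma F}\Lambda,\quad
\|M\|^2\le\frac{\Gamma F}K,\quad
\|M\|_\infty^2\le\frac{\Gamma F}{\sqrt{K\Lambda}} .
\end{equation}
Write $h=\lambda\omega-K\rho M-\psi$ with
$\psi=(1-\Pi_N)(\lambda\omega-K\rho M)$. When \eqref{dH}--\eqref{dI} are
combined, the terms $\Lambda\int\omega_xr$ cancel, and so do the terms
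$K\int\rho\tr\omega M$. What remains is
\[
F'=-\|\omega_x\|^2-\lambda A^2-\Lambda\int(p-\tilde p)r
-\Lambda K\int\rho\tr M^2+T_1+\dots+T_6 ,
\]
where the $T_i$, and their bounds by \eqref{sizes} and Young's inequality,
are as follows:
\begin{align*}
T_1&=\int(p-\tilde p)\omega_x-\int\frac r\rho S_x\omega
\le\Gamma b\|r\|\|\omega_x\|
\le\frac14\|\omega_x\|^2+\frac{\Gamma b^2}\Lambda F,\\
T_2&=\int\tr(\Lambda\rho-u_x)\omega^2\le\Gamma b\Lambda A^2
\le\frac\lambda4A^2+\frac{\Gamma b^2\Lambda^2}\lambda F,\\
T_3&=-\Lambda\int\frac{\rho_x}\rho\,\omega r
\le\Gamma\Lambda\|\omega\|_\infty\|r\|
\le\frac18\big(\lambda A^2+\|\omega_x\|^2\big)
+\frac{\Gamma\Lambda}{\sqrt\lambda}F,\\
T_4&=\Lambda\int\tr(u_x+\lambda)\omega M
\le\frac{\Gamma b\Lambda\lambda}{\sqrt K}F,\\
T_5&=\Lambda\int\frac r\rho S_xM\le\Gamma b\Lambda\|r\|\|M\|_\infty
\le\Gamma b\Big(\frac\Lambda K\Big)^{1/4}F,\\
T_6&=\int\tr\psi(\omega-\Lambda M)\le\Gamma\|\psi\|\sqrt F
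\le\frac18\|\omega_x\|^2+\Gamma\Big(\frac{\lambda^2}{N^2}+\frac KN\Big)F .
\end{align*}
For $T_3$ we used
$\|\omega\|_\infty^2\le2\|\omega\|\|\omega_x\|
\le\Gamma\lambda^{-1/2}(\lambda A^2+\|\omega_x\|^2)$. For $T_6$ we used
$\|(1-\Pi_N)f\|\le\|f_x\|/N$ for $f\in H^1_0$, and
$\|(\rho M)_x\|\le\Gamma\|r\|\le\Gamma\sqrt F$.

By the choice of $\lambda,K,N$, each coefficient of $F$ in these bounds is at
most $\Gamma b^2/\Lambda$. Moreover $\int(p-\tilde p)r\ge\Gamma^{-1}H$, so
that
\[
\frac\lambda2A^2+\Lambda\int(p-\tilde p)r+\Lambda K\int\rho\tr M^2
\ge\frac F\Gamma .
\]
Thus, for $C_0$ and $j$ large enough,
\[
F'\le\Big(-\frac1G+\frac G\Lambda\Big)F .
\]
We integrate this and, as in \cite{ERS}, apply Jensen's inequality
$\int_0^tG^{-1}\ge t^2/\int_0^tG$. In view of \eqref{equiv} this is the
asserted estimate. The bound on $h$ is immediate from $\|M\|\le\|r\|$.
\end{proof}

Part (i) provides the continuity needed for the Krylov--Bogoliubov argument.

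\begin{cor}\label{exist}
For every $a>0$, every $\gamma\ge1$ and every noise \eqref{noise}, the
semigroup $(P_t)$ has an invariant probability measure on $\X$. Every such
measure $\mu$ satisfies, for all $k\ge1$,
\[
\int\Big(\|u\|_{H^1}^k+\|\rho\|_{H^1}^k+\|1/\rho\|_\infty^k
+\|u_{xx}\|^2\Big)\,\mu(dz)\le C(k,a,\gamma,Q).
\]
\end{cor}

\begin{proof}
The sets $\X_L=\{\N\le L\}$ are compact for $\dd$. By \eqref{lyap} the
measures $\mu_T=T^{-1}\int_0^TP_t(z,\cdot)\,dt$ satisfy
$\sup_T\mu_T(\X\setminus\X_L)\le C(z)/L$. Hence they converge weakly on
$(\X,\dd)$ along a sequence $T\to\infty$. The limit $\mu$ obeys the same tail
bound.

Let $f$ be bounded and $\dd$-Lipschitz. By Theorem \ref{contr}(i) and
\eqref{xi}, $P_tf$ is $\dd$-continuous on each $\X_L$. It therefore agrees on
$\X_L$ with a continuous function on $(\X,\dd)$ that is bounded by
$\|f\|_\infty$. Letting $L\to\infty$ we find
$\int P_tf\,d\mu_T\to\int P_tf\,d\mu$ along the sequence. Since
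$|\int(P_tf-f)\,d\mu_T|\le2t\|f\|_\infty/T$, the measure $\mu$ is invariant.

If $\mu$ is any invariant measure, \eqref{lyap} gives
\[
\int(W_k\wedge L)\,d\mu\le\int\big((e^{-ct}W_k+C)\wedge L\big)\,d\mu .
\]
Letting $t\to\infty$ and then $L\to\infty$ we get $\int\N^k\,d\mu\le C$.
Finally, $\int\|u_{xx}\|^2d\mu\le\int\E_z\Xi_0\,\mu(dz)\le C$ by invariance
and \eqref{xi}.
\end{proof}

\section{Polynomial stability}

We say that \emph{the first $N$ modes are forced} if each of the functions
$\sin(\pi ix)$, $1\le i\le N$, can be written as $\sum_kc_k\sigma_k$ with
$\sum_kc_k^2<\infty$. For example, let $\sigma_k=\alpha_k\sin(\pi kx)$. Then
the condition holds if $\alpha_1,\dots,\alpha_N\ne0$, however small these
numbers are. If no $\alpha_k$ vanishes, it holds for every $N$.

\begin{theorem}\label{mix}
For all $a>0$, $\gamma\ge1$ and $Q>0$ there are $N$ and $\ell$ with the
following property. If \eqref{noise} holds and the first $N$ modes are
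forced, then \eqref{ns} has exactly one invariant probability measure $\mu$
on $\X$. For every $q\ge1$ there is $C_q$ such that
\[
\Big|P_tf(z)-\int f\,d\mu\Big|\le C_q\,\N(z)^\ell\,(1+t)^{-q}
\]
for all $z\in\X$, all $t\ge0$ and all $f$ with $|f|\le1$ and
$|f(z)-f(z')|\le\dd(z,z')$.
\end{theorem}

\begin{proof}
Write $W=W_1$. We first show that solutions return to a neighbourhood of the
state of rest $(1,0)$.

\begin{lemma}\label{return}
There is $R_0=R_0(a,\gamma,Q)$ such that the following holds for each
$\delta>0$. Let $\B=\{\N\le R_0,\ E\le\delta\}$, and let $\vartheta$ be the
first integer time at which two independent solutions, started from $z$ and
$z'$, both lie in $\B$. Then
\[
\P(\vartheta>n)\le Ce^{-cn}\big(W(z)+W(z')\big),
\]
with $c,C>0$ independent of $z,z',n$.
\end{lemma}

\begin{proof}
Let $z^0_t$ be the solution with $\eta=0$. Theorem \ref{mom} applies to it
and gives $\N(z^0_t)\le C+Ce^{-ct}\N(z)^\ell$. Put $R_0=C+2$. The energy of
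$z^0_t$ is nonincreasing, and \eqref{en} holds for it with $Q=0$. Hence
$E(z^0_t)\le2\EE(z)/t$. So, given $R$, for all large $T$ and all $z$ with
$\N(z)\le R$ we have $\N(z^0_T)\le R_0-1$ and $E(z^0_T)\le\delta/2$.

These paths stay in a fixed sublevel set of $\N$. On such sets $\N$ and $E$
are uniformly continuous functions of $(X,u)\in H^2\times H^1$. Applying
Lemma \ref{local} on finitely many consecutive intervals, we find $\delta'>0$
such that $z_T\in\B$ whenever $\N(z)\le R$ and
$\sup_{t\le T}\|\eta\|_{H^3}\le\delta'$. The last event has positive
probability, because $\eta$ is a centred Gaussian element of a separable
Banach space.

The rest is the usual Harris argument. Let $\mathbf W=W(z)+W(z')$. By
\eqref{lyap}, for all large $T$ its expectation at time $T$ is at most
$\mathbf W/4+C_*$, where $C_*$ does not depend on $T$. Fix such an integer
$T$ for which, in addition, the pair moves from $\{\mathbf W\le4C_*\}$ into
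$\B\times\B$ in time $T$ with probability at least some $p_0>0$. Let
$\mathbf P$ be the $T$-step kernel of the pair, killed on landing in
$\B\times\B$, and let $s=p_0/(4C_*)$. Then $\mathbf P(1+s\mathbf W)$ is at
most $1+s\mathbf W/2$ on $\{\mathbf W>4C_*\}$, and at most $1-p_0/2$
elsewhere. Hence $\mathbf P(1+s\mathbf W)\le\kappa(1+s\mathbf W)$ for some
$\kappa<1$, and the lemma follows by iteration.
\end{proof}

\noindent\emph{Choice of $N$.} For the function $G$ of Theorem \ref{contr}
there is $C_1=C_1(a,\gamma)\ge1$ with
\[
\int_i^{i+1}G\le C_1\big(\Xi_i^{2j+1}+\tilde\Xi_i^{2j+1}\big),
\]
where $\tilde\Xi$ refers to $\tz$. With the constant of Corollary \ref{avg}
put
\[
B=2C_1B_{2j+1},\qquad \Lambda=2B^2,\qquad N=\lceil\Lambda^{13}\rceil .
\]
These numbers depend only on $a,\gamma,Q$. By assumption there is a linear
map $h\mapsto\mathsf c(h)$ from the range of $\Pi_N$ to the square summable
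sequences such that $\sum_k\mathsf c_k(h)\sigma_k=h$. We shall choose a
number $L\ge1$ and afterwards $\delta>0$.

\smallskip
\noindent\emph{The controlled solution.} Let $z,\tz\in\B$, so that
$\dd(z,\tz)^2\le C\delta$. Let $z_t$ be the solution from $z$. Let $\tz_t$ be
the solution from $\tz$ with the feedback \eqref{feed}, which is switched off
at the stopping time
\[
\tau=\inf\Big\{t:\ \int_0^tG\ge B(t+1)+2C_1L\Big\}.
\]
The coefficients of the feedback are locally Lipschitz in the Lagrangian
variables of $\tz$, so Lemma \ref{local} defines $\tz_t$ up to a possible
blow-up time. With $L'=B+2C_1L$ we have
\[
-\frac{t^2}{Bt+L'}+\frac{Bt+L'}\Lambda\le-\frac t{2B}+\frac{2L'}{B^2}.
\]
Thus Theorem \ref{contr}(ii) gives, for $t\le\tau$,
\begin{equation}\label{close}
\dd(z_t,\tz_t)^2\le C_L\,\delta\,g(t)\,e^{-t/(2B)} .
\end{equation}
Put $\mathsf c_t=\mathsf c(h(t))$ before $\tau$ and before blow-up, and
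$\mathsf c_t=0$ afterwards. Then
$|\mathsf c_t|^2\le C_L\delta\,G(t)e^{-t/(2B)}$. By the definition of $\tau$,
\begin{equation}\label{cost}
\int_n^{n+1}|\mathsf c_t|^2dt\le\kappa_n:=C_L'\,\delta\,e^{-n/(4B)} ,
\end{equation}
with a non-random constant $C'_L$. Consequently
\[
D_t=\exp\Big(-\int_0^t\mathsf c\cdot d\beta
-\frac12\int_0^t|\mathsf c|^2ds\Big)
\]
is a uniformly integrable martingale, and $\tilde\P=D_\infty\P$ is equivalent
to $\P$. Under $\tilde\P$ the processes $\beta_k+\int_0^\cdot\mathsf c_k$ are
independent Brownian motions. By uniqueness $\tz_t$ coincides with the
solution of \eqref{ns} driven by them. In particular it does not blow up, and
it has the transition semigroup $(P_t)$ under $\tilde\P$.

Suppose that $\sum_n\kappa_n\le1$. Then $\P(\mathcal A)^2\le
3\,\tilde\P(\mathcal A)$ for every event $\mathcal A$, by the Cauchy--Schwarz
inequality. If $n<\tau\le n+1$, one of the sums
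$\sum_{i\le n}\Xi_i^{2j+1}$ and $\sum_{i\le n}\tilde\Xi_i^{2j+1}$ is at least
$B_{2j+1}(n+1)+L$. We apply Corollary \ref{avg} to the first sum under $\P$
and to the second under $\tilde\P$. This gives, for every $q$,
\begin{equation}\label{tau}
\P(n<\tau\le n+1)\le C_q(n+1+L)^{-q},
\end{equation}
with $C_q$ independent of $L$, $\delta$ and $z,\tz\in\B$. We now fix $L$ so
that the right side with $q=2$ has sum over $n$ at most $\frac14$. Then we
fix $\delta$ so small that $\sum_n\kappa_n\le1$ and
$\sum_n(e^{\kappa_n}-1)^{1/2}\le\frac14$.

\smallskip
\noindent\emph{A renewal inequality.} For integers $n\ge0$ define the
$\mathcal F_n$-measurable weights
\[
\pi_n=\mathbf 1_{\{\tau>n\}}\prod_{i<n}\min\Big(1,\frac{D_{i+1}}{D_i}\Big),
\qquad
\tilde\pi_n=\frac{\pi_n}{D_n}
=\mathbf 1_{\{\tau>n\}}\prod_{i<n}\min\Big(1,\frac{D_i}{D_{i+1}}\Big).
\]
Both sequences start from $1$ and are nonincreasing, and
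$\E\pi_n=\tilde\E\tilde\pi_n$. The two measures on $\X$
\[
\nu_n=\E\big[(\pi_n-\pi_{n+1})\mathbf 1_{\{z_{n+1}\in\,\cdot\}}\big],\qquad
\tilde\nu_n=\tilde\E\big[(\tilde\pi_n-\tilde\pi_{n+1})
\mathbf 1_{\{\tz_{n+1}\in\,\cdot\}}\big]
\]
are therefore nonnegative and have the same mass $m_n$. By \eqref{cost},
\[
m_n\le\P(n<\tau\le n+1)+\E\Big|1-\frac{D_{n+1}}{D_n}\Big|
\le\P(n<\tau\le n+1)+(e^{\kappa_n}-1)^{1/2}.
\]
Together with \eqref{tau} and \eqref{lyap} this shows
\begin{equation}\label{mass}
\sum_nm_n\le\frac12,\qquad m_n\le C_q(n+1)^{-q},\qquad
\int W\,d(\nu_n+\tilde\nu_n)\le C .
\end{equation}

Let $f$ be as in the theorem and let $T\ge1$ be an integer. The Markov
property under $\P$ and under $\tilde\P$ gives
\begin{equation}\label{dec}
P_Tf(z)-P_Tf(\tz)=\E\big[\pi_T\big(f(z_T)-f(\tz_T)\big)\big]
+\sum_{n<T}\int P_{T-n-1}f\,d(\nu_n-\tilde\nu_n).
\end{equation}
Since $\pi_T\le\min(1,D_T)$, Theorem \ref{mom} shows that
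$\E[\pi_Tg(T)]\le C$. By \eqref{close} the first term on the right of
\eqref{dec} is thus at most $Ce^{-T/(4B)}$ in absolute value.

For integers $t\ge0$ let $\Delta(t)\le2$ be the supremum of
$|P_tf(z)-P_tf(\tz)|$ over all $z,\tz\in\B$ and all $f$ as in the theorem.
Put $\Delta(t)=2$ for $t<0$. The strong Markov property of two independent
solutions at time $\vartheta$ gives
\begin{equation}\label{gen}
|P_tf(\xi)-P_tf(\xi')|\le\E_{\xi,\xi'}\Delta(t-\vartheta),
\qquad \xi,\xi'\in\X .
\end{equation}
We integrate this against the measure $m_n^{-1}\nu_n\otimes\tilde\nu_n$,
whose marginals are $\nu_n$ and $\tilde\nu_n$, omitting terms with $m_n=0$.
Fix $q$, and define $s\in(0,1)$ by $(1-s)^{-q}=\frac32$. By \eqref{mass} and
Lemma \ref{return}, the total mass of the contributions to \eqref{dec} with
$n+1+\vartheta>sT$ is at most
\[
\sum_{n+1>sT/2}m_n+CTe^{-csT/2}\le C_qT^{-q}.
\]
The other contributions have total mass at most $\frac12$. Hence
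\[
\Delta(T)\le C_qT^{-q}+\frac12\max_{(1-s)T\le t\le T}\Delta(t).
\]
The finite number $\Delta^*(T)=\max_{1\le t\le T}t^q\Delta(t)$ therefore
satisfies $\Delta^*(T)\le C_q+\frac34\Delta^*(T)$. This proves
$\Delta(T)\le4C_qT^{-q}$.

\smallskip
By \eqref{gen} and Lemma \ref{return} we now have, for all $z,z'\in\X$ and
all integers $T\ge1$,
\[
|P_Tf(z)-P_Tf(z')|\le C_qT^{-q}\big(W(z)+W(z')\big).
\]
Let $\mu$ be any invariant measure. By the proof of Corollary \ref{exist} it
integrates $W$. Integrating in $z'$ gives
$|P_Tf(z)-\int f\,d\mu|\le C_qT^{-q}W(z)$. For $t\in[T,T+1)$ we apply
$P_{t-T}$ to this inequality and use \eqref{lyap}. For $t<1$ there is nothing
to prove. This is the asserted estimate. It holds for every invariant
measure, and bounded $\dd$-Lipschitz functions determine measures on $\X$.
Hence the invariant measure is unique.
\end{proof}

\end{document}
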